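\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\def\ZZ{{\mathbb Z}}\def\RR{{\mathbb R}}\def\CC{{\mathbb C}}\def\KK{{\mathbb K}}
\def\cA{{\mathcal A}}\def\cC{{\mathcal C}}\def\cE{{\mathcal E}}\def\cI{{\mathcal I}}
\def\cL{{\mathcal L}}\def\cO{{\mathcal O}}\def\cR{{\mathcal R}}
\def\sA{{\mathsf A}}\def\sB{{\mathsf B}}\def\sC{{\mathsf C}}\def\sK{{\mathsf K}}\def\sP{{\mathsf P}}
\def\db{\bar\partial}\def\rD{{\mathrm D}}\def\eps{\varepsilon}\def\dm{\diamond}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title{On the o-minimality of $Gq$-sums}
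\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we construct one polynomially bounded o-minimal structure in which every real power series solution of an analytic equation $G(x,y(q_1x),\dots,y(q_mx))=0$, linear or not, is the expansion of a unique definable solution. No condition is imposed on the Newton polygon, on the singular directions, or on the distinct positive numbers $q_j$. The same structure defines the $Gq$-multisums of Marotte and Zhang for all $q>1$. The proof rests on an extension of $Gq$-summation that works along singular directions, preserves reality, and commutes with composition as well as with products.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the geometry of the functions produced by $q$-Borel--Laplace summation. We first describe the situation for differential equations, which serves as a model.

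The Euler series $\sum_{n\ge0}(-1)^nn!\,x^{n+1}$ solves $x^2y'+y=x$, and so does its Borel sum $\int_0^\infty e^{-\xi/x}(1+\xi)^{-1}d\xi$. Multisummation extends this construction to non-linear meromorphic differential equations \cite{Br}, and it respects products, derivatives and composition. The strongest form of this good behaviour is a theorem of van den Dries and Speissegger \cite{DS}: the real multisums in the positive direction generate a polynomially bounded o-minimal structure.

Let us recall the terminology \cite{vdD}. Given a family of real functions, a set is \emph{definable} if it is obtained from their graphs and from semialgebraic sets by finitely many products, Boolean operations and projections. The structure is \emph{o-minimal} if each definable set has finitely many connected components. It is \emph{polynomially bounded} if each definable function of one variable grows at most polynomially at infinity. In a structure with both properties, no construction can produce an oscillating germ or a non-zero flat germ. The sums therefore satisfy exactly the identities and inequalities that their series satisfy.

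\medskip
We now turn to $q$-difference equations. For $q>1$, the equation $x\,y(qx)+y(x)=1$ has the divergent solution $\hat E_q(x)=\sum_{n\ge0}(-1)^nq^{n(n-1)/2}x^n$. Its $Gq$-sum in the sense of Zhang \cite{Zh99} is $\cL^0_q\big((1+\xi)^{-1}\big)$, where
\begin{equation}\label{eq:Laplace}
\cL_q^d\phi(x)=\int_0^{\infty e^{id}}\frac{\phi(\xi)}{e_q(\xi/x)}\,\frac{d\xi}{\xi},\qquad
e_q(x)=\sqrt{2\pi\log q}\;e^{(\log(\sqrt q\,x))^2/(2\log q)} .
\end{equation}
By iterating such transforms, Marotte and Zhang \cite{MZ} summed the power series solutions of all linear analytic $q$-difference equations. Other processes exist; see \cite{DVZ,RSZ}. Dreyfus and Zhang \cite{DZ} proved that $Gq$-summation respects the product of two solutions of linear equations whose only slope is $1$. They conjectured that it is a ring morphism, and named the $q$-Painlev\'e equations among their motivations.

We ask for much more. Can one choose a solution for every formal solution of every equation, so that all of them lie in a single o-minimal structure? To our knowledge, o-minimality was not known even for the sum of $\hat E_q$. There are three obstacles.
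\begin{itemize}
\item Products create new levels. The square $\hat E_q^2$ already needs two \cite{MZ,DZ}, and non-linear operations lead to infinitely many.
\item Composition does not respect $q$. The change of variable $x\mapsto x+x^2$ commutes with no non-trivial dilation.
\item The positive direction may be singular, as it is for $\hat E_q(-x)$. The lateral sums are then not real, and their average is not multiplicative.
\end{itemize}
The answer is nevertheless positive. We write $\RR_{\rm an}$ for the real field with the restricted analytic functions.

\begin{thm}\label{thm:main}
There is a polynomially bounded o-minimal expansion $\RR_{Gq}$ of $\RR_{\rm an}$ with the following properties.
\begin{enumerate}
\item Let $q_1,\dots,q_m$ be distinct positive numbers, let $G\in\RR\{x,z_1,\dots,z_m\}$ be non-zero, and let $\hat y\in x\RR[[x]]$ be a formal solution of
\begin{equation}\label{eq:main}
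G\big(x,y(q_1x),\dots,y(q_mx)\big)=0 .
\end{equation}
Then $\hat y$ is the asymptotic expansion of exactly one definable germ at $0^+$. This germ is analytic for $x>0$ and solves \eqref{eq:main}.
\item The same holds for a formal solution $\hat Y\in(x\RR[[x]])^n$ of a system $F(x,Y(x),Y(qx))=0$, where $0<q\ne1$ and $F\in\RR\{x,Z,Z'\}^n$, provided that $\det\partial_{Z'}F(x,\hat Y(x),\hat Y(qx))$ is not the zero series.
\item Let $G$ and $\hat y$ be as in (1), with complex coefficients. For all but finitely many $d$ modulo $2\pi$, the series $\hat y$ is the expansion of a definable holomorphic solution on a sector around the direction $d$. Between two consecutive exceptional directions, these solutions are analytic continuations of each other.
\item For every $q>1$, every $Gq$-multisum in a direction $d$ is definable on a sector around $d$.
\end{enumerate}
\end{thm}

The analytic content of Theorem \ref{thm:main} is the following summation theorem.

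\begin{thm}\label{thm:algebra}
There is a $\CC$-algebra $\cA$ of germs at $0^+$, smooth for $x\ge0$ and analytic for $x>0$, with the following properties.
\begin{enumerate}
\item The Taylor map $f\mapsto\hat f$ is injective on $\cA$. We call its image $\hat\cA$.
\item $\cA$ contains $\CC\{x\}$ and all $Gq$-multisums in the direction $0$, for all $q>1$.
\item $\cA$ is stable under complex conjugation, differentiation, substitution into holomorphic functions, and division whenever the quotient is bounded. If $f,g\in\cA$ and $\hat g=ax^k+\cdots$ with $a>0$ and $k\ge1$, then $f\circ g\in\cA$.
\item $\hat\cA$ contains every solution $\hat y\in x\CC[[x]]$ of every equation \eqref{eq:main} with $0\neq G\in\CC\{x,z_1,\dots,z_m\}$.
\end{enumerate}
\end{thm}

In particular, the product formula of \cite{DZ} holds for any number of levels, whenever both of its sides are defined. Here are some consequences of Theorem \ref{thm:main}.
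\begin{itemize}
\item The solutions in (1) and (2), for all equations and all multipliers together, lie in one Hardy field that is closed under composition. An example is the sum of the solution $x+x^4+\cdots$ of the first $q$-Painlev\'e equation $y(x)=x+y(x)^2y(qx)y(x/q)$; this series was studied in \cite{Jo}.
\item Let $y$ be such a solution, definable on $(0,r]$, and fix $k$ and $n$. The number of isolated zeros of $P(x,y(a_1x),\dots,y(a_kx))$ in $(0,r)$ is bounded uniformly over all real polynomials $P$ of degree at most $n$ and all $a_i\in(0,1]$.
\item Let $\Phi$ be a real analytic self-map of $(\RR^n,0)$, invertible or not. Every formal curve through $0$ with $\Phi(\hat\gamma(x))=\hat\gamma(\lambda x)$, $0<\lambda\ne1$, is the expansion of a unique definable curve, and this curve is invariant.
\item The expansion of $\RR_{Gq}$ by the exponential is o-minimal by \cite{Sp}. For each $t>0$, it defines the Mordell integral $s\mapsto\int_\RR e^{-(s-w)^2/2t}(1+e^w)^{-1}dw$ on the whole real line.
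\end{itemize}
We do not treat non-real multipliers, or equations that contain derivatives.

Our method avoids the Borel planes. We describe a sum by a \emph{tower} of almost holomorphic functions of $\log x$, graded by their Gaussian decay, and in this description the algebraic operations become formal. Several ideas are borrowed. Towers are modelled on the quasi-functions of Malgrange and Ramis \cite{MR}, written with $\db$ in the manner of Dyn'kin \cite{Dy}. Their uniqueness comes from a variant of Carlson's theorem, in the spirit of Ilyashenko's Phragm\'en--Lindel\"of theorems for cochains \cite{Il}. Real sums are obtained by taking half of the Stokes automorphism, as in \'Ecalle's median summation \cite{Ec}. O-minimality is deduced from the criterion of Rolin, Speissegger and Wilkie \cite{RSW}. To verify it, we restrict functions to arcs as in \cite{RSS}, and we use derivations as in \cite{Wi}. The closest o-minimality results are \cite{DS,RSS,RSeS}, which deal with Gevrey divergence, and \cite{KRS}, which deals with Dulac series.

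The paper is organized in the following way.

{\bf Section \ref{sec:towers}:} We define towers, prove their uniqueness, and show that $Gq$-multisums are given by towers.

{\bf Section \ref{sec:algebra}:} We construct $\cA$ and prove the first three parts of Theorem \ref{thm:algebra}.

{\bf Section \ref{sec:equations}:} We sum the formal solutions of \eqref{eq:main}, allowing $G$ to have summable coefficients; see Theorem \ref{thm:closure}.

{\bf Section \ref{sec:proof}:} We pass to several variables and prove Theorem \ref{thm:main}.

\section{Revisiting $Gq$-summation in the logarithmic chart}\label{sec:towers}

We put $x=e^{-s}$ and $s=\sigma+i\tau$, and we regard functions of $x$ as functions of $s$. A \emph{half-plane} is a set $\{\sigma>R\}$, and \emph{periodic} means $2\pi i$-periodic. Functions take their values in complex Banach spaces. We fix a smooth $\theta:\RR\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

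A continuous function $u$ is \emph{regular} if the distribution $\db u$ is a continuous function. By mollification, the Leibniz rule, the chain rule with holomorphic maps, and Stokes' formula hold for regular functions. We write
$$\sC h(s)=\frac1\pi\iint\frac{h(w)}{s-w}\,d\Re w\,d\Im w$$
for the Cauchy transform. If $h$ is bounded and integrable, then $\sC h$ is continuous, $\db\sC h=h$, and $|\sC h|\le 2\|h\|_\infty+\|h\|_{L^1}$.

\subsection{Spaces of functions with Gaussian weights}

We use four \emph{types} $\dm\in\{\circ,+,-,\star\}$. Put $\tau_\circ=0$, $\tau_\pm=\max(\pm\tau,0)$, $\tau_\star=|\tau|$, and
$$W^\dm_{A,\eps}(\tau)=\exp\big(A|\tau|^{2/3}-\eps\,\tau_\dm\big).$$
For $a,b\ge0$, let $\cO^\dm(a,b)$ be the space of germs of continuous functions on half-planes such that
\begin{equation}\label{eq:O}
|u(s)|\le C\,e^{-a\sigma^2+b\tau^2+A\sigma}\,W^\dm_{A,\eps}(\tau)
\end{equation}
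for some $C,A,\eps>0$. The type $\star$ will correspond to a non-singular direction, and the types $\pm$ to the two sides of a singular one. We have $\cO^\star=\cO^+\cap\cO^-$ and
\begin{equation}\label{eq:rules}
\cO^\circ(a,b)\,\cO^\dm(a',b')\subset\cO^\dm(a+a',b+b'),\qquad \cO^\circ(a,b)\subset\cO^\star(a,b')\ \text{ if } b<b'.
\end{equation}
The factor $e^{A|\tau|^{2/3}}$ allows us to use the cut-off function $\chi(s)=\theta(2-|\tau|/\sigma^3)$, whose gradient is bounded for $\sigma\ge1$. Indeed, since $\sigma^2\le|\tau|^{2/3}$ when $|\tau|\ge\sigma^3$,
\begin{equation}\label{eq:cut}
\text{if $u\in\cO^\dm(0,b)$ vanishes for $|\tau|\le\sigma^3$, then $u\in\cO^\dm(a,b)$ for all $a$.}
\end{equation}

The sums themselves will live on the \emph{quadrants} $Q_R=\{|\tau|<\sigma-R\}$, $R>0$. Note that $\Re s^2\ge R\sigma$ on $Q_R$. For $c\ge0$, let $I_c$ be the space of germs of continuous functions on quadrants that are $O(|e^{-cs^2}|e^{A\sigma})$ for some $A$. Then $I_aI_b\subset I_{a+b}$, and $\cO^\circ(a,b)\subset I_a$ for $b\le a$. We put
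$$\cR=I_0,\qquad \hat\cR=\varprojlim\cR/I_c,$$
and we keep the notation $I_c$ for the filtration of $\hat\cR$.

We say that $f\in\cR$ has the \emph{expansion} $\hat f=\sum f_nx^n$ if, for each $N$, $f-\sum_{n<N}f_nx^n=O(x^N)$ on some quadrant. Elements of $I_c$ with $c>0$ have expansion $0$, so this notion also makes sense in $\hat\cR$. If $g\in\hat\cR$ has an expansion $\hat g$ and $\Phi$ is a holomorphic map near $\hat g(0)$, then $\Phi(g)\in\hat\cR$ is well defined and has the expansion $\Phi(\hat g)$.

\subsection{Three lemmas of Phragm\'en--Lindel\"of type}

\begin{lem}\label{lem:PL}
A holomorphic $f\in\cR$ whose class in $\hat\cR$ is zero vanishes identically.
\end{lem}

\begin{proof}
For large $R$, the function $F(w)=f(R+\sqrt w)$ is bounded for $\Re w\ge0$. For each $n$, $F(w)e^{nw}$ is bounded on the positive axis. The Phragm\'en--Lindel\"of principle, applied in the two quarter-planes and then in the half-plane, gives $|F(w)|\le e^{-n\Re w}\sup|F|$. Let $n\to\infty$.
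\end{proof}

\begin{lem}\label{lem:periodic}
Let $u$ be regular, bounded and periodic, with $\db u\in\cO^\circ(c,0)$ and $c>0$. There are a series $\hat u=\sum u_nx^n$, constants $C,A$ and a half-plane on which
$$\Big|u-\sum_{n<N}u_nx^n\Big|\le C\,e^{N^2/4c+AN}|x|^N\qquad(N\ge0).$$
In particular $|u_N|\le Ce^{N^2/4c+AN}$. If $\hat u=0$, then $u\in\cO^\circ(c,0)$.
\end{lem}

\begin{proof}
After multiplication by $\theta(\sigma-R)$, $u$ is a bounded function of $x$ with bounded support, and $h=\partial u/\partial\bar x$ is $O(e^{-c\sigma^2+A'\sigma})$. By Liouville's theorem, $u=\sC h$ in the $x$-plane. Now use
$$\frac1{x-w}=-\sum_{n<N}\frac{x^n}{w^{n+1}}+\frac{x^N}{w^N(x-w)},\qquad \sup_w|w^{-N}h(w)|\le Ce^{(N+A')^2/4c}.$$
For the last assertion, take $N=\lfloor2c\sigma\rfloor$.
\end{proof}

The next lemma plays the role of the relative Watson lemma of \cite{MR}.

\begin{lem}\label{lem:Carlson}
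Let $0\le b<a$, and let $u\in\cO^\dm(b,b)$ be regular with $\db u\in\cO^\dm(a,b)$. Assume either that $\dm=\pm$, or that $\dm=\circ$ and $u\in I_a$. Then $u\in\cO^\star(a,a)$.
\end{lem}

\begin{proof}
Suppose $\dm=+$. Put $\eta=a-b$ and $v=\theta(\sigma-R)e^{bs^2}u$ with $R$ large. Then
$$|v|\le Ce^{A\sigma}W^+_{A,\eps},\qquad|\db v|\le Ce^{-\eta\sigma^2+A\sigma}W^+_{A,\eps}.$$
Let $\nu$ lie in the strip $-\eps<\Im\nu<0$. If $\Re\nu<-A$, then $e^{\nu s}v$ tends to $0$ at infinity, so Liouville's theorem gives
$$e^{\nu s}v=\sC\big(e^{\nu s}\,\db v\big).$$
At each point, both sides are holomorphic in $\nu$ on the whole strip. Hence the identity holds on the whole strip. Taking $\nu=\lambda-i\eps/2$ with $\lambda\in\RR$, we get
$$|v(s)|\le C\exp\Big(-\lambda\sigma+\frac{(\lambda+A+1)^2}{4\eta}+\frac\eps2|\tau|\Big),$$
with $C$ independent of $\lambda$. The choice $\lambda=2\eta\sigma-A-1$ yields $|u|\le Ce^{-a\sigma^2+b\tau^2+(A+1)\sigma+\eps|\tau|/2}$. This suffices, because $b<a$. The case $\dm=-$ is symmetric.

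Suppose $\dm=\circ$ and $u\in I_a$. Then $u\,\db\theta(\tau)\in\cO^\star(a,b)$. So the cases already treated apply to $(1-\theta(\tau))u$ and to $\theta(\tau)u$.
\end{proof}

\subsection{Towers}

A \emph{set of levels} is a finitely generated additive submonoid $\Gamma\ne\{0\}$ of $[0,\infty)$. For real $t\ge0$, let $t^+$ be the least element of $\Gamma$ greater than $t$. Note that
\begin{equation}\label{eq:plus}
c+t^+\ge(c+t)^+\qquad(c\in\Gamma,\ t\ge0).
\end{equation}

\begin{dfn}\label{dfn:tower}
A \emph{tower of order $b\in\Gamma$ and type $\dm$} is a family $U=(U_c)_{c\in\Gamma}$ of regular germs on half-planes, zero for $c<b$, whose partial sums $U_{\le t}=\sum_{c\le t}U_c$ satisfy
\begin{align}
&U_b\in\cO^\circ(b,b), &&\db U_b\in\cO^\circ(b^+,b),\label{eq:lead}\\
&U_c\in\cO^\dm(c,c), &&\db U_{\le c}\in\cO^\dm(c^+,c)\qquad(c>b).\label{eq:higher}
\end{align}
We call $U_b$ the \emph{leading term} and $[U]=\sum_cU_c\in\hat\cR$ the \emph{value}. If $b=0$, we also require $U_0$ to be bounded and periodic. In that case $[U]$ has an expansion $\hat U$, by Lemma \ref{lem:periodic}. A \emph{truncated tower} is such a family given only up to some level.
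\end{dfn}

By \eqref{eq:rules}, we have $\db U_{\le t}\in\cO^\dm(t^+,t)$ for every real $t>b$. So $\Gamma$ can always be enlarged, by inserting zero terms. If $U^b$ is a tower of order $b$ for each $b\in\Gamma$, then $\sum_bU^b$ is a tower of order $0$ and type $\circ$.

\begin{lem}\label{lem:operations}
Consider towers of a fixed type $\dm$.
\begin{enumerate}
\item Let $U,V$ have orders $b,b'$. For any bounded bilinear product, $(UV)_c=\sum_{c'+c''=c}U_{c'}V_{c''}$ defines a tower of order $b+b'$ and value $[U][V]$.
\item Let $U$ have order $0$, and let $\Phi$ be holomorphic near $\hat U(0)$. Then
$$\Phi(U)_c=\sum_{k\ge0}\frac1{k!}\sum_{\substack{c_1+\dots+c_k=c\\ c_i>0}}\Phi^{(k)}(U_0)(U_{c_1},\dots,U_{c_k})$$
defines a tower of order $0$ and value $\Phi([U])$.
\item Let $U^b$ have order $b$ for each $b\in\Gamma$, and let $\Phi$ be holomorphic near $\hat U^0(0)$. Then $\Phi(\sum_b[U^b])=\sum_b[V^b]$, where
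\begin{equation}\label{eq:Vb}
V^b=\sum_{k\ge0}\frac1{k!}\sum_{\substack{b_1+\dots+b_k=b\\ b_i>0}}\Phi^{(k)}(U^0)(U^{b_1},\dots,U^{b_k})
\end{equation}
is a tower of order $b$. Its leading term depends only on the leading terms of the $U^{b'}$ with $b'\le b$.
\end{enumerate}
\end{lem}

\begin{proof}
All the sums are finite at each level, and the bounds on the terms follow from \eqref{eq:rules}. The Leibniz rule and the chain rule give
\begin{equation}\label{eq:Leibniz}
\db(UV)_{\le t}=\sum_{c\le t}\big(U_c\,\db V_{\le t-c}+\db U_{\le t-c}\,V_c\big),\qquad
\db\Phi(U)_{\le t}=\sum_{c\le t}\Phi'(U)_c\,\db U_{\le t-c}.
\end{equation}
By \eqref{eq:rules} and \eqref{eq:plus}, each summand lies in $\cO^\circ(t^+,t)$. If $t$ exceeds the total order, one factor of each non-zero summand has type $\dm$, and then so does the summand. The values are given by Taylor's formula. Part (3) follows from (1) and (2).
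\end{proof}

\begin{prop}\label{prop:unique}
\begin{enumerate}
\item Let $U$ be a tower, possibly truncated, of order $b$ and type $+$ or $-$. Assume $U_b\in I_{b^+}$; for $b=0$ this means $\hat U=0$. Then $U_{\le c}\in\cO^\star(c^+,c^+)$ for each level $c$ of $U$. In particular $[U]=0$ if $U$ is not truncated.
\item Let $U$ be a tower of order $0$ and type $\circ$ with $[U]\in I_b$, $b\in\Gamma$. Then $U_{\le b}\in\cO^\circ(b,b)$.
\end{enumerate}
\end{prop}

\begin{proof}
The remark on $b=0$ is Lemma \ref{lem:periodic}. Argue by induction on $c$. If $U_{<c}\in\cO^\star(c,c)$, then $U_{\le c}$ lies in the same space as $U_c$, and we apply Lemma \ref{lem:Carlson} to it with the pair $(c^+,c)$.

In (1), the type is $\circ$ only at $c=b$, and there $U_b\in I_{b^+}$ by hypothesis. In (2), for every $c<b$ we have $U_{\le c}\equiv[U]\equiv0$ modulo $I_{c^+}$. So the induction gives $U_{<b}\in\cO^\star(b,b)$.
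\end{proof}

\subsection{$Gq$-multisums in terms of towers}

We recall the definition from \cite{MZ}; the case of two levels is also given in \cite[\S2]{DZ}. A series $\hat f=\sum f_nx^n$ is \emph{$Gq$-multisummable in the direction $d$} if there are $p_1,\dots,p_k>1$ with the following properties. The series $\phi_0=\sum f_n(p_1\cdots p_k)^{-n(n-1)/2}\xi^n$ converges. For $1\le j\le k$, the function $\phi_{j-1}$ continues analytically to an infinite sector around $d$, where it is $O(e_{p_j}(A\xi))$ at infinity; one then puts $\phi_j=\cL_{p_j}^d\phi_{j-1}$. The \emph{multisum} is $\phi_k$. In \cite{MZ}, the $p_j$ are powers of $q$ determined by the levels. By Cauchy's theorem, all directions close to $d$ give the same multisum.

\begin{prop}\label{prop:MZ}
A $Gq$-multisum of $\hat f$ in the direction $0$ is equal, on a half-plane, to the sum of a tower of order $0$ and type $\star$ with finitely many non-zero terms and expansion $\hat f$.
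\end{prop}

\begin{proof}
A convergent series is a tower with one term. So it suffices to show that this form is preserved by one transform $\cL^0_p$. Put $t=\log p$ and
$$\Lambda(F,\beta)(s)=\frac1{\sqrt{2\pi t}}\int_{\Im w=\beta}F(w)\,e^{-(s-w)^2/2t}\,dw .$$
With $\xi=e^{-w}$, we have $\cL_p^0\phi(s)=\Lambda(\phi,0)(s+t/2)$. Real translations preserve towers, so we study $\Lambda(\phi,0)$.

Suppose $\phi=U_{c_0}+\dots+U_{c_r}$ on a half-plane, where $0=c_0<\dots<c_r$ are consecutive levels. Put $F_j=\theta(\Re w-R)\,U_{\le c_j}$ with $R$ large, and
$$\kappa_j=\frac1{1+2tc_j},\qquad\tilde c_j=\kappa_jc_j,\qquad\tilde c_{r+1}=\frac1{2t},\qquad E_j(\beta)=c_j\beta^2+\frac{(\tau-\beta)^2}{2t}.$$
The convex function $E_j$ takes its minimum $\tilde c_j\tau^2$ at $\beta=\kappa_j\tau$. By Stokes' formula, $\partial_\beta\Lambda(F_j,\beta)=-2i\Lambda(\db F_j,\beta)$. A Gaussian integration gives, for $\sigma\ge0$,
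\begin{equation}\label{eq:Gauss}
|\Lambda(\db F_j,\beta)(s)|\le Ce^{-\tilde c_{j+1}\sigma^2+A\sigma+E_j(\beta)}\,W(\beta)\qquad(0\le j\le r),
\end{equation}
where $W$ is a weight of type $\star$ if $j\ge1$, and $W=1$ if $j=0$. For $j=r$, we have used that $\db F_r$ is supported in $R\le\Re w\le R+1$.

The partial sums of the new tower are $\tilde F_j(s)=\Lambda(F_j,\kappa_j\tau)(s)$ for $j\le r$, and the holomorphic function $\tilde F_{r+1}=\Lambda(\phi,0)$. The function $\tilde F_0$ is bounded and periodic. Its expansion is obtained from that of $\phi$ by $x^n\mapsto e^{tn^2/2}x^n$, as required. Since $\db\tilde F_j=\kappa_j\Lambda(\db F_j,\kappa_j\tau)$, the conditions on $\db\tilde F_j$ follow from \eqref{eq:Gauss}. It remains to prove that $\tilde F_{j+1}-\tilde F_j\in\cO^\star(\tilde c_{j+1},\tilde c_{j+1})$.

For $j<r$, we have
$$\tilde F_{j+1}-\tilde F_j=\Lambda(F_{j+1}-F_j,\kappa_{j+1}\tau)-2i\int_{\kappa_j\tau}^{\kappa_{j+1}\tau}\Lambda(\db F_j,\beta)\,d\beta .$$
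The first term is in the required space by the same Gaussian integration. In the second, $E_j(\beta)\le E_j(\kappa_{j+1}\tau)=(\tilde c_{j+1}-\delta)\tau^2$ with $\delta>0$, and \eqref{eq:Gauss} applies.

For $j=r$, let $\beta_0$ have a small fixed modulus and the sign of $\tau$. Then
$$\tilde F_{r+1}-\tilde F_r=\Lambda(\phi-F_r,\beta_0)-2i\int_{\kappa_r\tau}^{\beta_0}\Lambda(\db F_r,\beta)\,d\beta .$$
On the line $\Im w=\beta_0$, the function $\phi-F_r$ vanishes for $\Re w\ge R+1$ and is $O(e^{(\Re w)^2/2t+A|\Re w|})$. So for large $\sigma$ the first term is $O(e^{-\sigma^2/2t+A'\sigma+(\tau-\beta_0)^2/2t})$. In the second term, $E_r(\beta)\le C+(\tau-\beta_0)^2/2t$. Both terms therefore lie in $\cO^\star(1/2t,1/2t)$.
\end{proof}

\section{The algebra of summable functions}\label{sec:algebra}

A series is the expansion of at most one value of a tower of order $0$ and type $+$, and likewise for the type $-$. These values are its lateral sums. This section defines a sum lying halfway between them and establishes its stability properties.

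\subsection{From one lateral sum to the other}

Fix $\Gamma$. For $g,g'\in\hat\cR$, we write $g\leadsto g'$ if for each $b\in\Gamma$ there are towers $U^{b,-}$ and $U^{b,+}$ of order $b$, of types $-$ and $+$, with the same leading term, such that
\begin{equation}\label{eq:leadsto}
g=\sum_b[U^{b,-}],\qquad g'=\sum_b[U^{b,+}].
\end{equation}
One may think of $g$ and $g'$ as the two lateral sums of one transseries. The relation is linear, and it persists when $\Gamma$ is enlarged.

\begin{lem}\label{lem:unipotent}
Let $g\leadsto g'$ and $c\in\Gamma$. If $g$ or $g'$ lies in $I_c$, then $g'-g\in I_{c^+}$.
\end{lem}

\begin{proof}
We show by induction that $[U^{b,\pm}]=0$ for $b<c$. If this holds for the orders below $b$, then $g\equiv U^{b,\pm}_b\equiv g'$ modulo $I_{b^+}$. For $b<c$ this gives $U_b^{b,\pm}\in I_{b^+}$, and Proposition \ref{prop:unique}(1) applies. For $b=c$ it is the assertion.
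\end{proof}

A \emph{chain} is a sequence $(g_n)_{n\in\ZZ}$ in $\hat\cR$ such that $g_n\leadsto g_{n+1}$ for all $n$, with a common $\Gamma$, and such that $g_0\leadsto g_1$ is realized by towers of order $0$ alone.

Let $0=c_0<c_1<\cdots$ be the elements of $\Gamma$. By linearity and Lemma \ref{lem:unipotent}, the $k$-th finite differences of a chain lie in $I_{c_k}$. So $g_n$ is a polynomial in $n$ modulo each $I_c$. These polynomials define $g_t\in\hat\cR$ for every real $t$. All the $g_t$ are congruent modulo $I_{c_1}$, so they have the same expansion.

\begin{dfn}
A holomorphic $f\in\cR$ is \emph{summable} if its class in $\hat\cR$ is $g_{1/2}$ for some chain $(g_n)$. We denote by $\cA$ the set of scalar summable functions.
\end{dfn}

A quadrant contains a sector around the positive $x$-axis. So a summable function is determined by its germ at $0^+$. By Cauchy's estimates, this germ is smooth up to $x=0$, with Taylor series $\hat f$.

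If $U$ has order $0$ and type $\star$, the constant sequence $[U]$ is a chain. Thus Proposition \ref{prop:MZ} gives Theorem \ref{thm:algebra}(2).

\subsection{Stability properties}

\begin{thm}\label{thm:stable}
Let $f$ be summable.
\begin{enumerate}
\item If $\hat f=0$, then $f=0$.
\item If $\Phi$ is holomorphic near $\hat f(0)$, then $\Phi(f)$ is summable. Finite tuples of summable functions are summable.
\item If $\hat f(0)=0$, then $f/x$ is summable.
\item If $a>0$ and $k\in\ZZ_{>0}$, then $f(ax^k)$ is summable.
\item If $f$ is scalar, then $f^*(s)=\overline{f(\bar s)}$ is summable. So $f$ is real for $x>0$ when $\hat f$ is real.
\item If $f$ is scalar and $\rho>0$, then $x\mapsto\big(z\mapsto f(xe^{xz})\big)$ is summable with values in $H^\infty(\{|z|<\rho\})$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $(g_n)$ be a chain for $f$.

(1) Proposition \ref{prop:unique}(1) gives $g_0=0$. Lemma \ref{lem:unipotent} then gives $g_n=0$ for all $n$. So $g_{1/2}=0$, and Lemma \ref{lem:PL} applies.

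(2) By Lemma \ref{lem:operations}(3), $(\Phi(g_n))$ is a chain. By Taylor's formula at $g_0$, $\Phi(g_t)$ is a polynomial in $t$ modulo each $I_c$. So the value of this chain at $1/2$ is $\Phi(g_{1/2})$. For tuples, take a common set of levels.

(3) Divide all the towers by $x$. The terms of level $0$ remain bounded, by Lemma \ref{lem:periodic}.

(4) The substitution $s\mapsto ks-\log a$ sends towers to towers of the same type, and multiplies the levels by $k^2$.

(5) The involution $*$ exchanges the types $+$ and $-$. So $(g^*_{1-n})$ is a chain, and its value at $1/2$ is $g_{1/2}^*$. The last claim follows from (1).

(6) For a function $u$, let $Su(s)$ be the continuous function $z\mapsto u(s-e^{-s}z)$ on the circle $|z|=2\rho$. On the support of $\chi$, this substitution changes $\sigma^2$ and $\tau^2$ by bounded amounts. Hence $S$ preserves each $I_c$, and $\chi S$ preserves each $\cO^\dm(a,b)$. When $b=0$, the factor $\chi$ is not needed. Also, $\db Su$ is $S\db u$ times a bounded factor.

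Given a tower $U$, put $\tilde U_0=SU_0$ and $\tilde U_c=\chi SU_c$ for $c>0$. Then
$$\db\tilde U_{\le c}=\chi\,\db SU_{\le c}+(1-\chi)\,\db SU_0+\db\chi\cdot S(U_{\le c}-U_0).$$
The last two terms are controlled by \eqref{eq:cut} and \eqref{eq:rules}. So $\tilde U$ is a tower of the same order and type, with value $S[U]$. It follows that $(Sg_n)$ is a chain and that $Sf$ is summable. Finally, Cauchy's formula gives a bounded linear map from the continuous functions on the circle to $H^\infty(\{|z|<\rho\})$; apply (2) to it.
\end{proof}

Let $\cA_n$ be the algebra of germs $\Phi(x,z)$, $z\in\CC^n$, that are summable with values in $H^\infty(\Delta)$ for some polydisc $\Delta$ centred at $0$. Thus $\cA_0=\cA$. The algebra $\cA_n$ contains $\CC\{x,z\}$, and $\Phi\mapsto\hat\Phi$ embeds it in $\CC[[x,z]]$. We write $\partial_j$ for $\partial/\partial z_j$.

\begin{cor}\label{cor:An}
\begin{enumerate}
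\item $\cA_n$ is stable under the $\partial_j$, and under division by $x$ when $x$ divides $\hat\Phi$.
\item If $\Phi\in\cA_n$ and $\phi\in(\cA_k)^n$ with $\hat\phi(0,0)=0$, then $\Phi(x,\phi)\in\cA_k$.
\item If $\Phi\in\cA_n$ and $\hat\Phi(0,z)=\alpha z_n$ with $\alpha\ne0$, there is $\phi\in x\cA_{n-1}$ with $\Phi(x,z_1,\dots,z_{n-1},\phi)=0$.
\item If $f\in\cA$, $a>0$, $k\in\ZZ_{>0}$ and $z_0\in\CC$, then $f(ax^ke^{x(z_0+z)})\in\cA_1$.
\end{enumerate}
\end{cor}

\begin{proof}
After shrinking the polydiscs, differentiation and composition are holomorphic maps between spaces $H^\infty$. So is the map sending $h$ close to $\alpha z_n$ to its root $\frac1{2\pi i}\oint z_n\,h^{-1}\partial_nh\,dz_n$. Now apply Theorem \ref{thm:stable}.
\end{proof}

Parts (1) and (3) of Theorem \ref{thm:algebra} follow. For derivatives, note that $\partial_zf(xe^{xz})|_{z=0}=x^2f'(x)$. For division, each non-zero element of $\cA$ is a power of $x$ times a unit. For composition, write $g=ax^ke^{xw}$ with $w\in\cA$, and use parts (4) and (2) of the corollary.

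\section{The summation of formal solutions}\label{sec:equations}

The aim of this section is the following statement, which contains Theorem \ref{thm:algebra}(4).

\begin{thm}\label{thm:closure}
Let $q_1,\dots,q_m$ be distinct positive numbers, and let $G\in\cA_m$ be non-zero. Every formal solution $\hat y\in x\CC[[x]]$ of \eqref{eq:main} belongs to $\hat\cA$.
\end{thm}

In \S\ref{ss:linear}, we solve the linear problem that adds one level to a tower. In \S\ref{ss:prep}, we construct the term of level $0$. The proof is completed in \S\ref{ss:proof}. We write $T_\ell u(s)=u(s-\ell)$ and $\ell_j=\log q_j$, so that $y(q_jx)=T_{\ell_j}y$.

\subsection{A linear $\db$-problem}\label{ss:linear}

Let $\hat a_1,\dots,\hat a_m\in\CC[[x]]$ be not all zero, with valuations $v_j\le\infty$ and leading coefficients $\alpha_j$. For $c>0$, put $\mu(c)=\min_j(v_j-2c\ell_j)$, and let $J(c)$ be the set of indices attaining this minimum.

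We call $c$ \emph{critical} if $J(c)$ has at least two elements. This means that $2c$ is a slope of the Newton polygon of the points $(\ell_j,v_j)$, so there are finitely many critical levels. A direction is \emph{singular} if it is the argument of a non-zero root of
$$\pi_c(X)=\sum_{j\in J(c)}\alpha_j\,e^{-c\ell_j^2}X^{v_j}$$
for some critical $c$. There are finitely many singular directions modulo $2\pi$.

\begin{prop}\label{prop:linear}
There is $\eta_0>0$, depending only on the $\ell_j$ and the $v_j$, with the following property. Let $\Gamma$ contain $\eta_0$ and the critical levels. Let $a_j$ be the leading term of a scalar tower of order $0$ with expansion $\hat a_j$, and put $L=\sum_ja_jT_{\ell_j}$. Let $\dm=\pm$; we also allow $\dm=\star$ if the direction $0$ is not singular. Suppose that $0<c\in\Gamma$, that $f$ is regular, and that
$$f,h\in\cO^\dm(c,c),\qquad\db f-Lh\in\cO^\dm(c^+,c).$$
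Then there is a regular $u\in\cO^\dm(c,c)$ with $\db u-h\in\cO^\dm(c^+,c)$.
\end{prop}

\begin{proof}
Using the involution $*$, we may assume that $\dm$ is $+$ or $\star$. Put $\eta=c^+-c$, so that $\eta\le0^+\le\eta_0$. Write $J=J(c)$ and $\mu=\mu(c)$.

\emph{Step 1: normalization.} Let $\ell_*$ be the midpoint of the smallest interval containing the $\ell_j$, $j\in J$. Put $\lambda_j=\ell_j-\ell_*$ and $p_j=\alpha_je^{-c\ell_j^2}$. Since $T_\ell\, e^{-cs^2}=e^{-cs^2+2c\ell s-c\ell^2}\,T_\ell$ as operators, we have
$$T_{-\ell_*}\,e^{cs^2+\mu s}\,L\,e^{-cs^2}=\sP+\sK,\qquad\sP=\sum_{j\in J}p_jT_{\lambda_j},\qquad\sK=\sum_{j=1}^mk_jT_{\lambda_j},$$
where $\db k_j\in\cO^\circ(\eta,0)$ and $|k_j|\le Ce^{-\delta_j\sigma}$. Here $\delta_j=1$ for $j\in J$, and $\delta_j=v_j-2c\ell_j-\mu>0$ for $j\notin J$. If $v_j=\infty$, we take $\delta_j$ finite and as large as we wish.

Choose $\eta_0$ so small that $\delta_j>2\eta_0|\lambda_j|$ for all $j$ and all critical $c$. If $c$ is not critical, the unique index in $J$ still attains the minimum at $c^+$, because no critical level lies between $c$ and $c^+$. In all cases, therefore,
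\begin{equation}\label{eq:delta}
\delta_j\ge2\eta\lambda_j,\quad\text{with equality only if $c$ is not critical and $\lambda_j>0$.}
\end{equation}
Replace $h$ by $e^{cs^2}h$ and $f$ by $T_{-\ell_*}(e^{cs^2+\mu s}f)$. Multiply both by a cut-off function of $\sigma$, so that they are defined on $\CC$ and vanish for $\sigma\le0$. Now
$$f,h\in\cO^\dm(0,0),\qquad r:=\db f-(\sP+\sK)h\in\cO^\dm(\eta,0).$$
We look for $u\in\cO^\dm(0,0)$ with $\db u-h\in\cO^\dm(\eta,0)$.

\emph{Step 2: a homotopy formula.} We construct convolution operators $\sA$ and $\sB$ such that
\begin{equation}\label{eq:homotopy}
\sA\sP+\db\sB=1 .
\end{equation}
If $c$ is not critical, then $\sP$ is a non-zero constant. We take $\sA=\sP^{-1}$ and $\sB=0$.

Let $c$ be critical. Put $\lambda=\max_{j\in J}\lambda_j>0$ and $p(\nu)=\sum_{j\in J}p_je^{\lambda_j\nu}$. Up to an exponential factor, $p(\nu)$ equals $\pi_c(e^{\nu/2c})$. So $p$ has finitely many real zeros, and none if $\dm=\star$. Moreover, there is $\eps_0>0$ such that $p$ has no zero with $0<|\Im\nu|\le\eps_0$. Define
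$$M(s)=\frac1{2\pi}\int_{\Im\nu=-\eps_0}\frac{e^{-\nu s}}{p(\nu)}\,d\nu\qquad(|\sigma|<\lambda).$$
On each half of the path, $1/p(\nu)$ is a multiple of $e^{\mp\lambda\nu}$ plus an exponentially smaller term. Integrating the main terms explicitly gives
$$|M(s)|\le Ce^{-\eps_0\tau}\big(1+|s-\lambda|^{-1}+|s+\lambda|^{-1}\big).$$
For $\tau<0$, we move the path to $\Im\nu=\eps_0$. The residues at the real zeros are polynomially bounded in $\tau$. Hence, for some $n$, the factor $e^{-\eps_0\tau}$ may be replaced by
$$\mathfrak w(\tau)=(1+|\tau|)^n\,e^{-\eps_0\tau_\dm}.$$

Put $\sA w(s)=\int_\RR M(it)\,w(s-it)\,dt$. Let $\sB$ be the convolution on $\CC$ with
$$N(s)=2\sum_{j\in J}p_j\big(\mathbf 1_{\sigma>0}-\mathbf 1_{\sigma>\lambda_j}\big)M(s-\lambda_j).$$
This kernel is supported in $|\sigma|\le\lambda$ and is bounded by $C(1+|s|^{-1})\mathfrak w(\tau)$. To check \eqref{eq:homotopy}, apply to the kernels the partial Fourier transform $\tilde N(\sigma,\nu)=\int N(s)e^{\nu s}d\tau$, with $\Im\nu=-\eps_0/2$. It turns $\db$ into $\frac12\partial_\sigma$, and $M(s-\lambda_j)$ into $e^{\lambda_j\nu}/p(\nu)$. So
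$$\tfrac12\,\partial_\sigma\tilde N=\delta(\sigma)-\sum_{j\in J}\frac{p_je^{\lambda_j\nu}}{p(\nu)}\,\delta(\sigma-\lambda_j),$$
which is the transform of the kernel of $1-\sA\sP$.

For $W=W^\dm_{A,\eps}$ with $\eps<\eps_0$, we have
\begin{equation}\label{eq:conv}
\int_\RR\mathfrak w(t)\,W(\tau-t)\,dt\le C\,(1+|\tau|)^{n+1}\,W(\tau).
\end{equation}
Indeed, $W(\tau-t)/W(\tau)\le e^{A|t|^{2/3}+\eps|t|}$, which suffices where $\mathfrak w$ decays. In the remaining case, $\dm=+$ and $t\le0$, the ratio is at most $C\exp(-\frac\eps2\max(0,|t|-|\tau|))$. So $\sA$ and $\sB$ preserve $\cO^\dm(0,0)$, and \eqref{eq:homotopy} holds on this space. Since $\sA$ acts only in $\tau$, it also preserves $\cO^\dm(\eta,0)$.

\emph{Step 3: the perturbation.} Fix constants $A$ and $\eps$ valid in the estimates \eqref{eq:O} for $f$, $\db f$, $h$, $r$ and the $\db k_j$. If $c$ is critical, take $\eps<\eps_0$. For $A'\ge2A+\eta+1$, consider the norms $\|w\|_i=\sup_\CC|w|/\omega_i$, where
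$$\omega_0=e^{A\sigma}W^\dm_{A,\eps},\qquad\omega_1=e^{A'\sigma}W^\dm_{A',\eps},\qquad\omega_2=e^{-\eta\sigma^2}\omega_1 .$$
Replace $k_j$ by $\theta(\sigma-R)\chi k_j$ with $R$ large, change $r$ accordingly, and put $\sK'=\sum_j(\db k_j)T_{\lambda_j}$. As in \eqref{eq:cut}, and whatever $R$ is, $\|r\|_2$ is finite, and $\sK'\sA$ and $\sK'\sB$ are bounded from $\|\cdot\|_0$ to $\|\cdot\|_2$.

We claim that, for $A'$ and then $R$ large enough, $\sK\sA$ has norm at most $1/2$ for each of the three norms. For a weight $e^{-\eta'\sigma^2+A''\sigma}W$ with $\eta'\in\{0,\eta\}$, the norm of $k_jT_{\lambda_j}\sA$ is at most
$$C\sup_{\sigma\ge R}\ \beta(\sigma)\,e^{(2\eta'\lambda_j-\delta_j)\sigma-A''\lambda_j}.$$
If $c$ is critical, $\beta$ is a polynomial, by \eqref{eq:conv} and because $|\tau|\le2\sigma^3$ on the support of $\chi$. If $c$ is not critical, $\beta=1$ and $C$ does not depend on the weight. The terms with equality in \eqref{eq:delta} and $\eta'=\eta$ are made small by the choice of $A'$. All the others tend to $0$ as $R\to\infty$. This proves the claim.

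Put $\phi_0=f-\sK\sB h$, $\phi_{k+1}=-\sK\sA\phi_k$, and $\phi=\sum_k\phi_k$. Then $\|\phi_k\|_0\le C2^{-k}$. By \eqref{eq:homotopy}, $\phi_0$ is regular and $\|\db\phi_0\|_1<\infty$. From $\db\phi_{k+1}=-\sK\sA\db\phi_k-\sK'\sA\phi_k$, we get $\|\db\phi_k\|_1\le C(k+1)2^{-k}$. So $\phi$ is regular. Define
$$u=\sA\phi+\sB h\in\cO^\dm(0,0),\qquad\psi=\db\phi-\sP h .$$
Then $\|\psi\|_1<\infty$ and $\phi=f-\sK u$. By \eqref{eq:homotopy}, $\db u=h+\sA\psi$. Applying $\db$ to $\phi=f-\sK u$ gives
$$(1+\sK\sA)\psi=r-\sK'u .$$
The right-hand side has finite norm $\|\cdot\|_2$. The operator $1+\sK\sA$ is invertible for $\|\cdot\|_2$, and injective on the larger space defined by $\|\cdot\|_1$. Hence $\|\psi\|_2<\infty$, and $\db u-h=\sA\psi\in\cO^\dm(\eta,0)$.
\end{proof}

\subsection{Preparation of the equation and the term of level zero}\label{ss:prep}

Let $G$ and $\hat y$ be as in Theorem \ref{thm:closure}. Put $\hat a_j=\partial_j\hat G(x,\hat y(q_1x),\dots,\hat y(q_mx))$.

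\begin{lem}\label{lem:prep}
After replacing the equation by another one satisfied by $\hat y$, we may assume that $q_1<\dots<q_m=1$ and $\hat a_m\ne0$. If $G$ is convergent, the new equation can be taken convergent.
\end{lem}

\begin{proof}
Choose a non-zero equation for $\hat y$ with $m$ minimal. Then $m\ge1$, by Theorem \ref{thm:stable}(1). Order the $q_j$, and replace $x$ by $x/q_m$ in the equation.

Suppose that all the $\partial_m^k\hat G$ vanish on $\hat y$. By Taylor's formula, $\hat G(x,\hat y(q_1x),\dots,\hat y(q_{m-1}x),z_m)=0$. So each $\partial_m^kG|_{z_m=0}$ is an equation for $\hat y$ with fewer variables, and hence is zero. This contradicts $G\ne0$. Thus there is a least $k\ge1$ such that $\partial_m^k\hat G$ does not vanish on $\hat y$, and we use the equation $\partial_m^{k-1}G$. The same argument works among convergent equations.
\end{proof}

We make these assumptions from now on. For $u\in x\CC[[x]]$ and $N\ge0$, write $u=u_{[N]}+x^Nu^{(N)}$, where $u_{[N]}$ is the Taylor polynomial of degree $N$. We call $u^{(N)}\in x\CC[[x]]$ the \emph{$N$-th tail} of $u$. The next lemma contains a rough estimate of Maillet type; for a single $q$, see \cite{Zh98}.

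\begin{lem}\label{lem:Maillet}
There are $\eta_1>0$ and a bounded periodic regular function $U_0$ with expansion $\hat y$ such that $\db U_0\in\cO^\circ(\eta_1,0)$.
\end{lem}

\begin{proof}
Let $v=\min_jv_j$, and let $\beta_j$ be the coefficient of $x^v$ in $\hat a_j$. Take $N>v$. By Taylor's formula and Corollary \ref{cor:An}, the tail $w=\hat y^{(N)}$ satisfies
$$\sum_j\beta_jq_j^N\,w(q_jx)=x\,\hat H\big(x,w(q_1x),\dots,w(q_mx)\big)$$
for some $H\in\cA_m$. For large $N$, the largest $q_j$ with $\beta_j\ne0$ dominates. So there is $Q$ such that $|\sum_j\beta_jq_j^{N+n}|\ge Q^{-n}$ for all $n\ge1$. By Lemma \ref{lem:periodic} and Cauchy's estimates, there are $B,C$ such that $|w_n|$ is at most $Q^n$ times the coefficient of $x^{n-1}$ in
$$C\sum_{i,k\ge0}e^{Bi^2}x^i\Big(C\sum_{l<n}|w_l|x^l\Big)^k .$$
For $B'\ge\max(B+1,\log Q)$, use the submultiplicative norm $\|u\|=\sum|u_n|e^{-B'n^2}$. If $\|w_{[n-1]}\|\le1/2C$, the displayed series has norm at most $4C$. Since $Q^le^{-B'(2l-1)}\le Qe^{-B'}$ for $l\ge1$, it follows that $\|w_{[n]}\|\le4CQe^{-B'}$. For large $B'$, induction gives $\|w\|\le1/2C$.

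So the coefficients of $\hat y$ satisfy $|y_n|\le C'e^{B'n^2}$. Put
$$U_0=\sum_ny_n\,e^{-ns}\,\theta(\sigma-2B'n).$$
The $n$-th term is bounded by $C'e^{-n\sigma/2}$. Only the terms with $\sigma-1\le2B'n\le\sigma$ contribute to $\db U_0$. The lemma follows, with $\eta_1=1/4B'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:closure}}\label{ss:proof}

We regard $G$ as a summable function with values in a space $H^\infty$, and choose a chain $(G_n)$ for it. Let $\Gamma$ contain the levels of this chain, the critical levels, $\eta_0$ and $\eta_1$. The evaluation map $\Phi(h,z)=h(z)$ is holomorphic. For $H$ and $g$ with expansions $\hat G$ and $\hat y$, put
$$\cE(H,g)=\Phi(H,T_{\ell_1}g,\dots,T_{\ell_m}g).$$
Given towers $H^b$ and $U^b$ of orders $b$, with $\hat H^0=\hat G$ and $\hat U^0=\hat y$, formula \eqref{eq:Vb} provides towers $V^b$ such that
\begin{equation}\label{eq:EV}
\cE\Big(\sum_b[H^b],\sum_b[U^b]\Big)=\sum_b[V^b].
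\end{equation}

\begin{lem}\label{lem:complete}
Let $\dm$ be as in Proposition \ref{prop:linear}. Suppose that the $H^{b'}$, $b'\le b$, and the $U^{b'}$, $b'<b$, are given and have type $\dm$. Let $U^b_b$ be a leading term as in \eqref{eq:lead}, equal to $U_0$ if $b=0$, such that $V_b^b\in I_{b^+}$. Then $U_b^b$ extends to a tower $U^b$ of order $b$ and type $\dm$, and $[V^b]=0$.
\end{lem}

\begin{proof}
Let $c>b$, and suppose that $U^b$ has been constructed at the levels below $c$. Then $V^b$ is a truncated tower at these levels. By Proposition \ref{prop:unique}(1), $V^b_{<c}\in\cO^\star(c,c)$.

Compute $V^b_c$ with the provisional value $U_c^b=0$, and put
$$f=-V^b_{\le c},\qquad h=-\db U^b_{<c}.$$
Both lie in $\cO^\dm(c,c)$. Expand $\db V^b_{\le c}$ by means of \eqref{eq:Leibniz}. The terms containing $\db U^b_{\le c}$ add up to $L\,\db U^b_{\le c}=-Lh$, where $L=\sum a_jT_{\ell_j}$ and $a_j$ is the derivative $\partial\Phi/\partial z_j$ evaluated on the terms of level $0$. The expansion of $a_j$ is $\hat a_j$.

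In every other term, $\db$ falls on a given tower or on some $U^b_{\le t}$ with $t<c$. So that term lies in $\cO^\dm(c^+,c)$, as in the proof of Lemma \ref{lem:operations}. Thus $\db f-Lh\in\cO^\dm(c^+,c)$. We now let $U_c^b$ be the function $u$ of Proposition \ref{prop:linear}, and \eqref{eq:higher} holds at the level $c$.

This constructs $U^b$ by induction. Finally, $[V^b]=0$ by Proposition \ref{prop:unique}(1).
\end{proof}

\begin{lem}\label{lem:chain}
There is a chain $(g_n)$ with expansion $\hat y$ such that $\cE(G_n,g_n)=0$ for all $n$.
\end{lem}

\begin{proof}
For $b=0$, the hypothesis of Lemma \ref{lem:complete} holds because $\hat y$ is a formal solution. Apply the lemma to the two towers of order $0$ that realize $G_0\leadsto G_1$. This gives $g_0\leadsto g_1$.

Suppose that $g_n$ has been constructed for some $n\ge1$. It is the value of a tower of order $0$ and type $\circ$. Let the towers $H^{b,\pm}$ realize $G_n\leadsto G_{n+1}$. By induction on $b$, we construct towers $U^{b,\pm}$ with a common leading term such that
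$$[V^{b,\pm}]=0,\qquad g_n-\sum_{b'\le b}[U^{b',-}]\in I_{b^+}.$$
For $b=0$, we use the leading term $U_0$. The second condition then holds by Lemma \ref{lem:periodic}.

Let $b>0$. The difference $g_n-\sum_{b'<b}[U^{b',-}]$ lies in $I_b$, and it is the value of a tower of type $\circ$. Let $Z$ be the partial sum of this tower up to the level $b$. By Proposition \ref{prop:unique}(2), $Z$ satisfies \eqref{eq:lead}. Take $U_b^{b,\pm}=Z$; this ensures the second condition. The leading term $V_b^b$ is the same for both signs. Modulo $I_{b^+}$, Taylor's formula gives
$$0=\cE(G_n,g_n)\equiv\sum_{b'<b}[V^{b',-}]+V^b_b=V_b^b .$$
So Lemma \ref{lem:complete} applies with both signs, and the induction continues.

Now $g_n=\sum_b[U^{b,-}]$. Put $g_{n+1}=\sum_b[U^{b,+}]$. Then $g_n\leadsto g_{n+1}$, and $\cE(G_{n+1},g_{n+1})=0$ by \eqref{eq:EV}. The $g_n$ with $n<0$ are obtained in the same way, with the signs exchanged.
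\end{proof}

Modulo each $I_c$, $\cE(G_t,g_t)$ is a polynomial in $t$ that vanishes on $\ZZ$. Hence $\cE(G,g_{1/2})=0$. It remains to realize $g_{1/2}$ by a holomorphic function.

\begin{lem}\label{lem:realize}
Let $c>0$ satisfy $v_m+2c\ell_j<0$ for all $j<m$. Let $F\in\cR$ be holomorphic, with expansion $\hat y$ and $\cE(G,F)\in I_c$. Then \eqref{eq:main} has exactly one holomorphic solution in $F+I_c$.
\end{lem}

\begin{proof}
Put $a=\partial_mG(x,T_{\ell_1}F,\dots,T_{\ell_m}F)$. Then $1/a=O(e^{v_m\sigma})$ on a quadrant. Let $\omega=|e^{-cs^2}|e^{B\sigma}$, with $B$ so large that $|\cE(G,F)/a|\le\omega/2$ on a quadrant. Consider the map
$$w\longmapsto w-a^{-1}\,\cE(G,F+w)$$
on the ball of holomorphic functions on $Q_R$ with $|w|\le\omega$.

Since $\ell_j\le\ell_m=0$, the translations $s\mapsto s-\ell_j$ send $Q_R$ into itself. On $Q_R$, we have $\omega\le e^{(B-cR)\sigma}$ and $T_{\ell_j}\omega\le Ce^{2c\ell_j\sigma}\omega$. So the Lipschitz constant of the map, for the norm $\sup|w|/\omega$, is at most
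$$C\sup_{\sigma\ge R}\ e^{v_m\sigma}\Big(e^{(B-cR)\sigma}+\sum_{j<m}e^{2c\ell_j\sigma}\Big).$$
This is less than $1/2$ for large $R$. The map then has a unique fixed point in the ball. Any two holomorphic solutions in $F+I_c$ correspond to points of the ball once $B$ and $R$ are large, so they coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closure}]
Let $c\in\Gamma$ be large. Modulo $I_c$, $g_{1/2}$ is a finite linear combination of the $g_n$. So it is represented modulo $I_c$ by a regular function $F_0$ with $\db F_0\in I_c$. For large $B$ and $R$, the function
$$F=F_0-e^{-cs^2+Bs}\,\sC\big(\mathbf 1_{Q_R}\,e^{cs^2-Bs}\,\db F_0\big)$$
is holomorphic on $Q_R$, and $F-F_0\in I_c$. Lemma \ref{lem:realize} gives a holomorphic solution $y\equiv g_{1/2}$ modulo $I_c$. By the uniqueness in that lemma, the germ $y$ does not depend on $c$. So its class in $\hat\cR$ is $g_{1/2}$, and $y\in\cA$.
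\end{proof}

\subsection{Non-singular directions}

Assume now that $G$ is convergent. For each $d\in\RR$, the series $\hat y(e^{id}x)$ solves the rotated equation, so it has a sum $y_d\in\cA$.

\begin{prop}\label{prop:glue}
If $d$ is not singular, then $y_{d+\delta}(x)=y_d(e^{i\delta}x)$ for all small real $\delta$.
\end{prop}

\begin{proof}
Rotation replaces $\pi_c(X)$ by $\pi_c(e^{id}X)$, so we may assume $d=0$. Apply Lemma \ref{lem:complete} with $b=0$ and $\dm=\star$, and use a constant chain in the proof above. This shows that $y_0$ is the value of a tower of type $\star$. The same holds for $y_\delta$ when $\delta$ is small.

Fix $c$ as in Lemma \ref{lem:realize}. The rotation $s\mapsto s-i\delta$ changes $e^{b\tau^2}$ by a factor $O(e^{2b|\delta\tau|})$. So, for small $\delta$, the tower of $y_0$ truncated at the level $c$ is still of type $\star$ after rotation. Rotation also preserves $I_c$. By Proposition \ref{prop:unique}(1), $y_0(e^{i\delta}x)-y_\delta(x)\in I_c$. Both functions solve the rotated equation, so they are equal by Lemma \ref{lem:realize}.
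\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

This section combines Theorems \ref{thm:stable} and \ref{thm:closure} with the following criterion of Rolin, Speissegger and Wilkie.

\begin{thm}[{\cite[\S3 and \S5]{RSW}}]\label{thm:RSW}
For each $n$, let $\cC$ be a sheaf of algebras of real $C^\infty$ functions on $\RR^n$ containing the analytic functions. Assume that:
\begin{enumerate}
\item $\cC$ is stable under partial derivatives and composition;
\item a germ of $\cC$ whose Taylor series vanishes is zero;
\item if a germ $f$ of $\cC$ at $0$ vanishes on $\{t_n=0\}$, then $f/t_n\in\cC$;
\item if a germ $f$ of $\cC$ satisfies $f(0)=0$ and $\partial_nf(0)\ne0$, then the implicit function defined by $f=0$ belongs to $\cC$.
\end{enumerate}
Then the expansion of the real field by the restrictions of functions of $\cC$ to compact boxes is o-minimal and polynomially bounded.
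\end{thm}

We shall define $\cC$ by testing functions on arcs with components in $\cA$. The delicate condition is (4), and for it we need a way to recognize the elements of $\hat\cA$.

\subsection{A derivation that detects summable series}

Put $\KK=\CC((x))$ and $\mathfrak m=x\CC[[x]]$. For $u\in\mathfrak m^n$, let
$$\cI(u)=\{\Phi\in\cA_n:\hat\Phi(x,u)=0\}.$$
Let $S(u)\subset\KK^n$ be the $\KK$-span of the gradients $\nabla_z\hat\Phi(x,u)$, $\Phi\in\cI(u)$. Let $\Omega$ be the $\KK$-vector space generated by symbols $\rD u$, $u\in\mathfrak m$, subject to the relations $\sum_i\lambda_i\rD u_i=0$ for all $n$, all $u\in\mathfrak m^n$ and all $\lambda\in S(u)$. For $u\in\CC[[x]]$, put $\rD u=\rD(u-u(0))$.

The relation coming from $z_{n+1}-\Phi+\hat\Phi(0,0)$ gives the chain rule
\begin{equation}\label{eq:chain}
\rD\,\hat\Phi(x,u)=\sum_i\partial_i\hat\Phi(x,u)\,\rD u_i\qquad(\Phi\in\cA_n,\ u\in\mathfrak m^n).
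\end{equation}
In particular, $\rD:\CC[[x]]\to\Omega$ is a derivation that vanishes on $\hat\cA$.

\begin{lem}\label{lem:dependence}
Let $u_1,\dots,u_k\in\mathfrak m$. If $\rD u_1,\dots,\rD u_k$ are linearly dependent, then $\cI(u_1^{(N)},\dots,u_k^{(N)})\ne0$ for some $N$.
\end{lem}

\begin{proof}
We may assume that the $u_i$ are distinct. The dependence involves only finitely many defining relations. So we can extend the tuple to some $u\in\mathfrak m^n$ such that
\begin{equation}\label{eq:meets}
S(u)\cap(\KK^k\times\{0\})\ne0 .
\end{equation}
We show by induction on $n\ge k$ that \eqref{eq:meets} implies the conclusion. This is clear for $n=k$. Let $n>k$, and write $u=(u',u_n)$.

Suppose first that $\partial_n\hat\Phi(x,u)=0$ for all $\Phi\in\cI(u)$. Then $\cI(u)$ is stable under $\partial_n$, so $\hat\Phi(x,u',z_n)=0$ for all $\Phi\in\cI(u)$. Writing $\Phi=\sum_j\Phi_jz_n^j$, we get $\Phi_j\in\cI(u')$ and
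$$\nabla\hat\Phi(x,u)=\sum_ju_n^j\,\big(\nabla\hat\Phi_j(x,u'),0\big).$$
Subspaces of $\KK^n$ are $x$-adically closed. Hence $S(u)\subset S(u')\times\{0\}$, and $u'$ satisfies \eqref{eq:meets}.

Otherwise, there is $\Phi\in\cI(u)$ with $\partial_n\hat\Phi(x,u)=\alpha x^v+\cdots$ and $\alpha\ne0$. Substitute
$$z_n=(u_n)_{[v+1]}+x^{v+1}z_n',\qquad z_i=(u_i)_{[2v+2]}+x^{2v+2}z_i'\quad(i<n).$$
By Taylor's formula at $u$, $\Phi$ becomes $x^{2v+1}(\alpha z_n'+O(x))$. By Corollary \ref{cor:An}, the equation $\Phi=0$ has a solution $z_n'=\phi\in x\cA_{n-1}$. Let $w=(u_i^{(2v+2)})_{i<n}$. The formal solution is unique, so $\hat\phi(x,w)=u_n^{(v+1)}$.

The substitution, with $z_n'=\phi$, therefore maps $\cI(u)$ into $\cI(w)$. By the chain rule, a vector $(\lambda,0)\in S(u)$ with $\lambda\in\KK^k$ yields the vector $(x^{2v+2}\lambda,0)\in S(w)$. So $w$ satisfies \eqref{eq:meets}. Since a tail of a tail is a tail, the induction hypothesis finishes the proof.
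\end{proof}

\begin{cor}\label{cor:kernel}
Let $u\in\mathfrak m$, and let $q_1,\dots,q_m$ be distinct positive numbers. If the elements $\rD(u(q_jx))$ are linearly dependent, then $u\in\hat\cA$. In particular, the kernel of $\rD$ is $\hat\cA$.
\end{cor}

\begin{proof}
The $N$-th tail of $u(q_jx)$ is $q_j^Nu^{(N)}(q_jx)$. By Lemma \ref{lem:dependence}, some $u^{(N)}$ satisfies the hypothesis of Theorem \ref{thm:closure}. For the last assertion, take $m=1$ and $q_1=1$.
\end{proof}

\subsection{A quasianalytic class in several variables}

Let $f$ be a complex-valued $C^\infty$ function on an open set $X\subset\RR^n$. A \emph{formal arc} in $X$ is an element $\hat\gamma\in\RR[[x]]^n$ with $\hat\gamma(0)\in X$. The series $f\circ\hat\gamma$ is defined by means of the Taylor series of $f$ at $\hat\gamma(0)$. We say that $f$ is \emph{admissible} if:
\begin{enumerate}
\item[(a)] $f\circ\gamma\in\cA$ for every real $\gamma\in\cA^n$ with $\gamma(0)\in X$;
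\item[(b)] $\rD(f\circ\hat\gamma)=\sum_i(\partial_if\circ\hat\gamma)\,\rD\hat\gamma_i$ for every formal arc $\hat\gamma$ in $X$.
\end{enumerate}
Admissibility is local, and it is preserved by composition with real admissible maps. By Theorem \ref{thm:stable}(2) and \eqref{eq:chain}, analytic functions are admissible, and so are holomorphic functions of admissible functions. Let $\cC$ be the sheaf of real functions all of whose partial derivatives, of all orders $\ge0$, are admissible.

\begin{prop}\label{prop:C}
The sheaf $\cC$ satisfies the hypotheses of Theorem \ref{thm:RSW}.
\end{prop}

\begin{proof}
Condition (1) follows from the chain rule.

(2) Let $f\in\cC$ be defined on a ball and flat at its centre. Let $\varphi$ be the restriction of $f$ to a diameter. The set of points $t$ at which $\varphi$ is flat is closed and non-empty. It is also open, because the germs $\varphi(t\pm x)$ belong to $\cA$ and Theorem \ref{thm:stable}(1) applies. So $\varphi=0$.

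(3) The quotient $f/t_n$ is smooth. Let $g=\partial^\beta(f/t_n)$. Then $t_n^{|\beta|+1}g$ belongs to $\cC$. Along an arc with $\hat\gamma_n\ne0$, property (a) for $g$ follows by division in $\cA$, and (b) follows from the Leibniz rule for $\rD$.

If $\hat\gamma_n=0$, then $\rD\hat\gamma_n=0$, and $\gamma_n=0$ in case (a). So (a) and (b) depend only on the restriction of $g$ to $\{t_n=0\}$. There $g$ coincides with the admissible function $\partial^\beta\partial_nf/(\beta_n+1)$.

(4) Let $f(t',\phi(t'))=0$, on a neighbourhood where $\partial_nf\ne0$ and the solution $\phi$ is unique. Property (b) for $\phi$ follows from (b) for $f$ along the formal arc $(\hat\gamma,\phi\circ\hat\gamma)$.

Now let $\gamma\in\cA^{n-1}$ be real. By (b), $\rD(\phi\circ\hat\gamma)=0$. By Corollary \ref{cor:kernel} and Theorem \ref{thm:stable}(5), $\phi\circ\hat\gamma$ is the expansion of a real $w\in\cA$. The function $f(\gamma,w)$ belongs to $\cA$ and is flat, so it vanishes. Hence $\phi\circ\gamma=w$, which proves (a).

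Finally, the derivatives of $\phi$ are analytic functions of the $\partial^\beta f(t',\phi)$. So they are admissible too.
\end{proof}

We define $\RR_{Gq}$ as the structure attached to $\cC$ by Theorem \ref{thm:RSW}. It is a polynomially bounded o-minimal expansion of $\RR_{\rm an}$.

\begin{lem}\label{lem:definable}
Every $f\in\cA$ is definable in $\RR_{Gq}$ on an interval $[0,r]$. If $f(e^{i\delta}x)\in\cA$ for all small real $\delta$, then $f$ is definable on a sector around the direction $0$.
\end{lem}

\begin{proof}
We prove the second assertion; for the first, put $\delta=0$ throughout. It suffices to show that the real and imaginary parts of the smooth function $\varphi(t,\delta)=f(t^2e^{i\delta})$ belong to $\cC$ near $(0,0)$. The conjugate of $\varphi$ is $f^*(t^2e^{-i\delta})$. The derivatives of $\varphi$ are combinations of the $f^{(k)}(t^2e^{i\delta})$ with analytic coefficients. Since $f^*$ and the $f^{(k)}$ satisfy the same hypothesis as $f$, we only need to show that $\varphi$ is admissible.

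Let $(\hat t,\hat\delta)$ be a formal arc. If $\hat t(0)\ne0$, then $\varphi$ is analytic at its origin. If $\hat t=0$, then $\varphi$ is constant along the arc and its gradient vanishes there, which gives (b). It also gives (a), since $t\in\cA$ and $\hat t=0$ imply $t=0$.

In the remaining case, write
$$\hat v:=\hat t^2e^{i\hat\delta}=e^{i\hat\delta(0)}ax^ke^{x\hat w},\qquad a>0,\ k\ge1,\ \hat w\in\CC[[x]].$$
By Corollary \ref{cor:An}(4), $\Psi(x,z)=f(e^{i\hat\delta(0)}ax^ke^{x(\hat w(0)+z)})$ belongs to $\cA_1$. We have $\hat f(\hat v)=\hat\Psi(x,\hat w-\hat w(0))$. So \eqref{eq:chain} gives
$$\rD\hat f(\hat v)=\hat f'(\hat v)\,x\hat v\,\rD\hat w=\hat f'(\hat v)\,\rD\hat v,$$
which proves (b). If the arc has components in $\cA$, then $\hat w$ is the expansion of the corresponding $w\in\cA$. Along the arc, $\varphi=\Psi(x,w-w(0))\in\cA$, which proves (a).
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:main}}

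In a polynomially bounded o-minimal structure, a flat definable germ at $0^+$ is zero. This gives the uniqueness statements.

(1) By Theorem \ref{thm:closure} and Theorem \ref{thm:stable}(5), $\hat y$ is the expansion of a real $y\in\cA$. The left-hand side of \eqref{eq:main} belongs to $\cA$ and is flat, so it vanishes. By Lemma \ref{lem:definable}, $y$ is definable.

(2) Replace $x$ by $q^jx$ in the system and apply $\rD$. By \eqref{eq:chain} and the hypothesis on the determinant, the components of $\rD(\hat Y(q^{j+1}x))$ lie in the span of those of $\rD(\hat Y(q^jx))$. So, for each component $\hat y$ of $\hat Y$, the $n+1$ elements $\rD(\hat y(q^jx))$, $0\le j\le n$, lie in a space of dimension at most $n$. Corollary \ref{cor:kernel} gives $\hat y\in\hat\cA$, and we conclude as in (1).

(3) Take the exceptional directions to be the singular directions of the convergent equation given by Lemma \ref{lem:prep}. For any other $d$, the function $y_d(e^{-id}x)$ solves the original equation, as in (1). By Proposition \ref{prop:glue} and Lemma \ref{lem:definable}, these solutions continue each other and are definable on sectors.

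(4) After a rotation, we may assume $d=0$. Nearby directions give the same multisum $f$. So Proposition \ref{prop:MZ} shows that $f(e^{i\delta}x)\in\cA$ for small $\delta$, and Lemma \ref{lem:definable} applies.\qed

\begin{rmk}
The $q$-Euler equation shows that Theorem \ref{thm:main} is sharp in two respects.

First, the difference $h$ of two solutions near $0^+$ satisfies $h(x)=-x\,h(qx)$. If $h\ne0$, its real or imaginary part changes sign infinitely often. So, in any o-minimal expansion of $\RR_{Gq}$, the $Gq$-sum is the only definable solution.

Second, the sectors cannot cross a singular direction. The $Gq$-sums of $\hat E_q$ in the directions $0$ and $2\pi$ differ by a non-zero multiple of $1/e_q(e^{i\pi}/x)$. This function oscillates along each ray $\arg x=d$ with $\pi<d<3\pi$. The second sum is definable on such a ray. Hence the first is not definable there in any o-minimal expansion of $\RR_{Gq}$.
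\end{rmk}

\end{document}
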